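# The symplectic mirror of an affine log Calabi–Yau variety is normal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pomerleano proved that the degree zero symplectic cohomology of an affine log Calabi–Yau variety is finitely generated, and asked whether it is a normal domain. We prove that it is, over every field, for every smooth affine log Calabi–Yau variety with maximal boundary. For maximally degenerate anticanonical pairs in characteristic zero, we also prove homological mirror symmetry over the smooth locus of its spectrum, up to a Brauer class of explicitly bounded order. No Lagrangian section is assumed.

## 1. Introduction

Let $X$ be a smooth connected complex affine variety of dimension $n$. A *model* of $X$ is a smooth projective compactification $M$ whose boundary $D=\bigcup D_i$ has simple normal crossings (snc), and for which the cone
$$\operatorname{Amp}(M)=\{H=\textstyle\sum\kappa_iD_i \text{ ample}:\ \kappa_i\in\mathbb R_{>0}\}$$
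is nonempty. We call $X$ *log Calabi–Yau* if it has logarithmic Kodaira dimension zero and carries a nowhere vanishing algebraic $n$-form $\Omega$ with at most simple poles along $D$.

The components along which $\Omega$ has a pole, and their strata, are *essential*. Their dual complex is $\Delta(M)$. The boundary is *maximal* if there is an essential $0$-stratum. All Floer groups are graded by $\Omega$.

The *positive Calabi–Yau pairs* of [P] are the models all of whose boundary components are essential. In general we do not assume that such a model exists.

### Previous results

Put $R=SH^0(X;k)$ and $Y=\operatorname{Spec}R$. For positive Calabi–Yau pairs, Pomerleano [P, Theorems 1.1, 1.2], building on [GP], proved that:

- $R$ is a finitely generated filtered deformation of the Stanley–Reisner ring $k[\Delta(M)]$;
- $SH^*(X)$ and all wrapped Floer groups are finite $R$-modules.

For maximal boundary in characteristic zero, he deduced that $Y$ is reduced, Gorenstein and Du Bois. Assuming that a *homological section* exists, he also identified the wrapped Fukaya category over the smooth locus of $Y$. These results leave open whether $Y$ is even irreducible. In [P, §5.4.1] he singles out, as "perhaps the most important question", whether $R$ is a normal domain.

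Homological mirror symmetry is now known for affine log Calabi–Yau surfaces [HK, Va] and for a large class of cluster varieties [HS]. This determines $R$ in those cases.

In arbitrary dimension, Keel–White–Yu [KWY], extending [KY], proved normality for a mirror algebra defined by non-archimedean disc counts. Budur [Bu] defined another mirror algebra using formal loops. He conjectures that it is normal, and identifies loop cohomology with polyvector fields when it is smooth. To my knowledge, neither algebra has been identified with $SH^0(X)$ in general.

### New results

**Theorem A.** *Let $X$ be a smooth affine log Calabi–Yau variety of dimension $n$ with maximal boundary, and let $k$ be any field. Then $Y=\operatorname{Spec}SH^0(X;k)$ is a geometrically integral, geometrically normal affine variety of dimension $n$. If $\operatorname{char}k=0$, it is Gorenstein and log canonical, with trivial canonical bundle.*

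Let $T=\{|z_1|=\dots=|z_n|=\epsilon\}$ be the small torus around an essential $0$-stratum. Since $\int_T\Omega\ne0$, evaluation on $T$ maps $H^n(X;\mathbb Z)$ onto $d\mathbb Z$ for some $d\geq1$.

**Theorem B.** *Let $(M,D)$ be a positive Calabi–Yau pair with maximal boundary, and let $\operatorname{char}k=0$. Let $U$ be the smooth locus of $Y$, whose complement has codimension at least two by Theorem A. There are a class $\alpha\in H^2_{\text{ét}}(U,\mathbb G_m)$ with $d\alpha=0$ and a $U$-linear equivalence*
$$\operatorname{Perf}\mathcal W(X)\otimes_{\operatorname{Perf}Y}\operatorname{Perf}U\ \simeq\ \operatorname{Perf}(U,\alpha).$$
*It sends a Lagrangian brane $L$ to a complex of rank $\pm L\cdot T$. Moreover, $SH^p(X)|_U\cong\bigwedge^pT_U$ for all $p$.*

In particular, if $Y$ is smooth and $d=1$, then $\operatorname{Perf}\mathcal W(X)\simeq\operatorname{Perf}Y$. This removes the homological section hypothesis from [P, Corollaries 1.4, 1.8], at the cost of the twist $\alpha$.

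I do not treat non-maximal boundary. Nor do I decide whether $Y$ has rational singularities, or whether $\alpha$ can be nonzero.

### Method

Pomerleano suggested that the one-dimensional boundary strata should smooth the double locus of $\operatorname{Spec}k[\Delta]$. We prove this without counting curves.

A divisor of singularities of $Y$ would degenerate to a union of walls of the dual fan. By comparing action filtrations, we show that this union is independent of the polarization and of blowups of strata (§§3–4). But any given wall can be partly removed by flipping a boundary curve (§5). Theorem B is proved in §6.

In §§2–5 we assume $n\ge3$. Smaller dimensions are reduced to this case at the end of §5.

## 2. Good models

Faces of $\Delta(M)$ with $n$ vertices are *facets*, and faces with $n-1$ vertices are *walls*. Let $\Sigma(M)$ be the cone complex over $\Delta(M)$. Blowing up an essential stratum gives another model, and stellarly subdivides $\Sigma(M)$. Put
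$$\Theta=\operatorname{div}\Omega+D\sim K_M+D.$$
This divisor is effective, and its support is the union of the inessential components.

Call a model *admissible* if $\Delta(M)$ is simplicial, is a rational homology manifold with the rational homology of $S^{n-1}$, and has three pairwise disjoint facets. Then each wall lies in exactly two facets, and any two facets are joined by a chain of adjacent facets.

Call an admissible model *good* if it has four pairwise disjoint facets, and each essential $1$-stratum is a $\mathbb P^1$ disjoint from $\Theta$. Both notions are preserved by blowups of essential strata.

**Lemma 2.1.** *A good model exists. Every model satisfies $H^1(M;\mathbb R)=0$.*

This is close to the "almost minimal" models of [KWY]. Step 2 is the local argument of [NXY].

*Proof. Step 1: a minimal model.* Start with a model $(M_0,D_0)$. For small $A\in\operatorname{Amp}(M_0)$ we have $K+D_0=K+(D_0-A)+A$, with $(M_0,D_0-A)$ klt. So [BCHM] applies to $K+D_0+B$ for all small boundary-supported $\mathbb R$-divisors $B$.

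By finiteness of ample models, for general rational $A\in\operatorname{Amp}(M_0)$ the divisors $B=tA$, $0<t\ll1$, lie in the interior of one full-dimensional chamber. Let $M_2$ be the ample model of this chamber.

The $(K+D_0)$-minimal model program with scaling of $A$ ends with a $\mathbb Q$-factorial dlt pair $(M_1,D_1)$ and a morphism $q:M_1\to M_2$. The image of $\Theta$ on $M_1$ is effective and semiample of Iitaka dimension zero. It is therefore zero, so $K+D_1\sim0$ and $A_1=q^*A_2$ with $A_2$ ample.

The program is an isomorphism away from $\Theta$. As $X$ is affine, its complement in $M_1$ has pure codimension one, and so equals $D_1$. Curves meeting $X$ are $A_1$-positive, so $q$ is an isomorphism on $X$.

For $B$ in the chamber, work on a common resolution and write $K+D_0+B$ as its pullback from $M_2$ plus an effective divisor $E(B)$. The coefficient of $E(B)$ along a divisor of $M_1$ is a nonnegative affine function of $B$ that vanishes at an interior point. Hence it vanishes identically. It follows that every component of $D_1$ has degree zero on $q$-contracted curves.

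*Step 2: $(M_1,D_1)$ is snc along each $1$-stratum $C$.* The minimal strata all have the same dimension [Ko, Theorem 4.40], so they are points. Since $K+D_1\sim0$, the different on $C$ is integral. Adjunction shows that $C\cong\mathbb P^1$ contains exactly two $0$-strata. The pair is snc at these points.

At any other point $x\in C$, take a local finite Galois cover, étale in codimension one, on which the $n-1$ components through $x$ become Cartier. We may assume that its group $G$ fixes the point above $x$.

The pair upstairs is dlt. The intersection $\tilde C$ of the Cartier components is therefore Cohen–Macaulay and generically reduced, with normal support. So $\tilde C$ is a smooth curve, and the pair upstairs is snc.

The residue of $\Omega$ is a $G$-invariant generator of $\omega_{\tilde C}$, so $G$ fixes $\tilde C$ pointwise. But the cover is étale over the general point of $C$. Thus $G$ is trivial.

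*Step 3: $q$ is an isomorphism near $C$.* A $q$-contracted curve meeting $C$ has degree zero on each component containing $C$. It therefore lies in all of them, and equals $C$. This is impossible, because $C$ has positive degree on the remaining component through either of its $0$-strata.

*Step 4.* Resolve $(M_2,D_2)$ by blowups over its non-snc locus. A large multiple of $A_2$ minus a suitable exceptional divisor is ample, so the result $M$ is a model.

Every log canonical centre meets the locus where $M$, $M_1$ and $M_2$ agree. Hence $\Delta(M)$ is the dual complex of $D_1$, and the essential $1$-strata avoid $\Theta$. By Kollár–Xu [KX, §§31–33], applied to $(M_1,D_1)$ and its strata, $\Delta(M)$ is a rational homology sphere and a rational homology manifold; compare [P, §5.3]. Repeated barycentric subdivision makes $M$ good.

Finally, $(M_2,D_2-\epsilon A_2)$ is klt and log Fano. Thus $M_2$ has rational singularities and $H^1(\mathcal O_{M_2})=0$. This gives $H^1(M;\mathbb R)=0$ for every model. ∎

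## 3. Comparing action filtrations

### 3.1 Floer-theoretic inputs

For a graded Liouville domain $W$, let $F^W_t\subset SH^0(W)$ be the intersection, over $a>t$, of the images of Floer cohomology of slope $a$. These spaces are finite-dimensional and form an exhaustive multiplicative filtration. Rescaling the Liouville form rescales $t$.

We use the standard properties of Viterbo transfer [Vi, Se, Ri, CO]. A graded exact embedding $W\hookrightarrow\operatorname{int}W'$ induces a unital ring map $SH^0(W')\to SH^0(W)$ that takes $F_t^{W'}$ into $F_t^W$. These maps are functorial, and invariant under deformations of the domains and the embedding. In particular, transfer is an isomorphism if the embedding deforms to an inclusion of domains with the same completion.

For rational $H=\sum\kappa_iD_i\in\operatorname{Amp}(M)$, a *potential* is a function $h=-\log\|s_H\|$ defined by a metric of positive curvature. Locally,
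$$h=-\sum\kappa_i\log|z_i|+\text{(smooth)}.$$
Write $\mathsf j$ for the complex structure and $d^ch=\frac1{2\pi}dh\circ\mathsf j$.

Suppose that the Liouville field $Z$ of a Liouville form $\lambda$ on $X$ satisfies $dh(Z)>0$ near $D$. The large sublevel sets $W$ of $h$ then have a common symplectic cohomology $SH^*(X,\lambda)$, and $F_t^W$ decreases as $W$ grows. Put
$$F^\lambda_t=\bigcap_WF^W_t,\qquad F^h=F^{-d^ch}.$$

The following input is [P, §§2, 4.1 and Corollary 4.22]. It is proved there for all "log nef" pairs, which include all our models.

**(P1)** *Let $H$ be integral, with potential $h$, and let $\omega_0=-dd^ch$. By [TMZ, Theorem 2.13] there is a path of symplectic forms $\omega_s=\omega_0+d\beta_s$ on $M$, with $\beta_0=0$, that keeps all strata symplectic and makes $D$ regularized at $s=1$. The change of form can be supported arbitrarily near $\operatorname{Sing}D$.*

*On $X$, the form $\omega_1$ has a primitive $\theta$ whose meridian periods tend to $-\kappa_i$, and $(X,\theta)$ is deformation equivalent to $(X,-d^ch)$. There are Liouville domains $X_m$ exhausting $(X,\theta)$, and an integer-indexed filtration $F^{\rm reg}$ on their common $SH^0$, with*
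$$\operatorname{gr}_{F^{\rm reg}}SH^0\cong k[\Delta(M)],\qquad \deg x_i=\kappa_i.$$

Put $F_t^{\rm reg}=F^{\rm reg}_{\lfloor t\rfloor}$. This filtration is defined by weighted winding numbers, and the Reeb periods of $\partial X_m$ converge to those numbers [P, Lemma 2.7]. Thus, for each non-integer $t>0$,
$$F_t^{X_m}=F_t^{\rm reg}\quad\text{for } m\gg0.\tag{1}$$

### 3.2 Monotonicity

For polarizations on possibly different models, write $H_1<H_2$ if the inequality holds along every boundary component of a common snc compactification.

**Lemma 3.1.** *Let $H_1<H_2$, with potentials $h_1,h_2$, and let $\mathcal T\subset\mathbb R$ be finite. There is an algebra isomorphism $SH^0(X,-d^ch_2)\to SH^0(X,-d^ch_1)$ taking $F_t^{h_2}$ into $F_t^{h_1}$ for all $t\in\mathcal T$.*

*Proof.* Near a boundary point of the common compactification, the vector field $-\sum|z_i|\partial_{|z_i|}$ increases both potentials. So outside a compact set no convex combination of $dh_1$ and $dh_2$ vanishes; compare [Se, §4]. Choose a sublevel set $W$ of $h_1$ containing this compact set, and so large that $F^W_t=F_t^{h_1}$ for $t\in\mathcal T$.

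Since $h_2-h_1\to\infty$, for large $c$ a regularized maximum $h$ of $h_1$ and $h_2-c$ equals $h_1$ near $W$ and $h_2-c$ near infinity. It is strictly plurisubharmonic and has no critical point outside $W$. Hence the transfer $SH^0(X,-d^ch)\to SH^0(W)$ is an isomorphism.

Moser's theorem for the linear homotopy from $h$ to $h_2-c$ identifies their large sublevel sets by an exact symplectomorphism that is the identity near the boundary. Composing gives the required map. ∎

### 3.3 Removing the regularization

We now identify $F^h$ with $F^{\rm reg}$. The forms $\omega_s$ need not tame $\mathsf j$, so we first inflate them along $D$. Norms are taken in a fixed metric on $M$.

**Lemma 3.2.** *There is a smooth function $g$, supported arbitrarily near $D$, with the following properties. The function $h+g$ is a potential for $H$. The forms*
$$\lambda_s=-d^c(h+g)+\beta_s$$
*have differentials that are symplectic on $M$. For some $c>0$, their Liouville fields satisfy $dh(Z_s)\geq c|dh|^2$ near $D$, uniformly in $s\in[0,1]$.*

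*Proof.* Let $u_i$ be the squared norm of the defining section of $D_i$. Given $\Lambda,\eta,\delta>0$, choose a smooth function $a:[0,\infty)\to[-\eta,\Lambda]$ that is supported in $[0,\delta]$, equals $\Lambda$ near $0$, and has integral zero. Solve $(ug_0')'=a$ with $g_0$ smooth and supported in $[0,\delta]$. Put $g=\sum g_0(u_i)$. Then
$$d\lambda_s=\omega_s+\sum_i a(u_i)\nu_i+O(\Lambda\delta).\tag{2}$$
Here $\nu_i$ is a fixed smooth semipositive $(1,1)$-form of complex rank at most one, whose kernel along $D_i$ is $TD_i$.

Consider a point of a stratum $D_I$, and numbers $a_i\ge0$ for $i\in I$. The Pfaffian of $\omega_s+\sum_Ia_i\nu_i$ has degree at most one in each $a_i$. All its coefficients are positive, since all strata are $\omega_s$-symplectic with their complex orientations. So this form is nondegenerate.

For nonempty $J\subset I$, put $\omega'=\omega_s+\sum_{I\setminus J}a_i\nu_i$. The same argument applies to $\omega'|_{TD_J}$. Through the symplectic complement of $TD_J$, the form $\omega'$ induces a form on $TM/TD_J$, whose matrix entries are ratios
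$$\pm\operatorname{Pf}(\omega'|_{TD_J+\langle x,y\rangle})\big/\operatorname{Pf}(\omega'|_{TD_J}).$$
Numerator and denominator have degree at most one in each $a_i$, and every coefficient of the denominator is positive. The entries are therefore bounded independently of the $a_i$, of $s$, and of the point.

Adding $\Lambda\sum_J\nu_i$ to $\omega'$ adds $\Lambda$ times a fixed positive $(1,1)$-form to the induced form. Fix $\Lambda$ so large that the induced form then always tames $\mathsf j$.

Now take $\eta$ and $\delta$ small. By (2) and compactness, all the $d\lambda_s$ are symplectic and $d\lambda_0$ is Kähler. Moreover, at each $p\in D$, with $J=\{i:p\in D_i\}$, the form induced by $d\lambda_s$ on $T_pM/T_pD_J$ tames $\mathsf j$.

Near $p$ we have
$$dh=\xi+O(1),\qquad \lambda_s=-\tfrac1{2\pi}\xi\circ\mathsf j+O(1),\qquad \xi=-\sum_{J}\kappa_i\,d\log|z_i|.$$
Tameness gives $dh(Z_s)\geq c'|\xi|^2-O(|\xi|)$ with $c'>0$. Since $|\xi|\to\infty$ at $D$, the estimate follows. ∎

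**Proposition 3.3.** *Let $M$ be a model with $\Delta(M)$ simplicial. For every rational $H\in\operatorname{Amp}(M)$ and every potential $h$,*
$$\operatorname{gr}_{F^h}R\cong k[\Delta(M)],\qquad\deg x_i=\kappa_i.$$

*Proof.* Rescale so that $H$ is integral. Put $N(t)=\dim F^{\rm reg}_t$. By (P1), this does not depend on the regularization.

Fix a large sublevel set $W$ of $h$. By Lemma 2.1, a basis of $H_1(W;\mathbb R)$ bounds $2$-chains in $M$, and we may take these disjoint from $\operatorname{Sing}D$. Choose the regularization so that $\omega_s=\omega_0$ near $W$ and near these chains. Then every $\beta_s$ is exact on $W$.

The closed form $\theta+d^ch-\beta_1$ has zero periods on meridians. Meridians generate $H_1(X;\mathbb R)$, so this form is exact.

Take $X_m\supset W$, and choose $g$ in Lemma 3.2 supported away from $X_m$. We obtain transfer maps
$$SH^0(X,\lambda_1)\longrightarrow SH^0(X_m)\longrightarrow SH^0(W).\tag{3}$$
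The composite is an isomorphism, because $W$ stays exactly embedded as we deform $\lambda_1$ to $\lambda_0$ and then scale $g$ to zero. The second map is thus a surjection between isomorphic Noetherian rings, hence an isomorphism. So both maps in (3) are isomorphisms.

Letting $m$ grow and using (1), we get $\dim F_t^W\geq N(t)$. This holds first for non-integer $t$, and then for all $t$ by right continuity. Since $W$ was arbitrary,
$$\dim F_t^h\geq N(t).\tag{4}$$

For the opposite inequality, keep one such regularization, and fix a finite set $\mathcal T\subset\mathbb R_{\geq0}$. Choose a rational $b>1$ close to $1$, and then a large $m$, so that $F^{X_m}_{b^2t}\subset F_t^{\rm reg}$ for $t\in\mathcal T$. Choose $g$ as above.

The Moser vector field of the family $b^s\lambda_{1-s}$ is
$$-(\log b)Z_{1-s}+\text{(a vector field smooth on } M).$$
By Lemma 3.2 it decreases $h$ near $D$, so its forward flow exists on all of $X$. This flow exactly embeds a large sublevel set of $(X,\lambda_1)$ into $(X,b\lambda_0)$. The embedding is a deformation of the trivial inclusion, so its transfer is an isomorphism.

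Combine this with (3), and with Lemma 3.1 for the potentials $h+g$ and $bh$. We obtain an algebra isomorphism $\phi$ with
$$\phi(F_t^h)\subset F_{b^2t}^{X_m}\subset F_t^{\rm reg}\qquad(t\in\mathcal T).$$
By (4), these inclusions are equalities. As $\mathcal T$ was arbitrary, $\dim F_t^h=N(t)$ for every $t$.

Finally take $\mathcal T=\{\kappa_i\}$. The filtration $F^{\rm reg}$ is generated by lifts of the $x_i$, so $F_t^{\rm reg}\subset\phi(F_t^h)$ for every $t$. Equality follows by dimension. ∎

## 4. Degenerating the singular locus

Let $k$ be algebraically closed. By (P1), $R$ is reduced of dimension $n$. Let $I\subset R$ be the radical ideal of the union of the $(n-1)$-dimensional components of $\operatorname{Sing}Y$. Our aim is to prove $I=R$. The ideal $I$ is invariant under all automorphisms of $R$, so it does not matter that the isomorphisms of §3 involve choices.

Fix an admissible model $M$, with $\Delta=\Delta(M)$ on the vertex set $V$. For a face $\tau$, let $P_\tau=(x_i:i\notin\tau)\subset k[\Delta]$, and let $\mathbb A^\tau$ be its zero set.

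For each rational $H\in\operatorname{Amp}(M)$, fix a potential and an isomorphism as in Proposition 3.3. Write $F^H$ for the filtration and $\kappa\in\mathbb Q^V_{>0}$ for the essential coefficients of $H$. Put $\kappa_\tau=\prod_{i\in\tau}\kappa_i$.

Smoothness is an open condition in the flat Rees family. Therefore $\operatorname{gr}(R/I)$ is supported in the singular locus of $\operatorname{Spec}k[\Delta]$, and its $(n-1)$-cycle has the form
$$z(H)=\sum_{\rho\text{ wall}}m_\rho[\mathbb A^\rho],\qquad m_\rho\geq0.$$
This cycle vanishes only if $I=R$. Counting monomials gives
$$e(H):=\lim_{t\to\infty}\frac{(n-1)!}{t^{n-1}}\dim F^H_t(R/I)=\sum_\rho\frac{m_\rho}{\kappa_\rho}.\tag{5}$$
Lemma 3.1 and rescaling show, even for polarizations on different models, that
$$b^{-1}H<H'<bH\quad\Longrightarrow\quad b^{1-n}e(H)\le e(H')\le b^{n-1}e(H).\tag{6}$$

We use the standard fact that, for modules of dimension at most $r$, the $r$-cycle of the associated graded module is additive and independent of the good filtration.

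Call $H$ *asymmetric* if no nontrivial automorphism of $\Delta$ fixes $\kappa$.

**Lemma 4.1.** *The cycle $z(H)$ is the same for all rational asymmetric $H\in\operatorname{Amp}(M)$.*

*Proof. Step 1: the asymmetric locus is connected.* Suppose that a transposition $(ij)$ is an automorphism of $\Delta$. If a facet $\sigma$ contains $i$ but not $j$, its neighbour across $\sigma\setminus i$ is $(\sigma\setminus i)\cup j$. So the set of facets containing $i$ or $j$ is closed under adjacency, and consists of all facets. This contradicts the existence of three disjoint facets.

Every nontrivial automorphism therefore has a fixed space of codimension at least two, and the asymmetric locus is connected. It now suffices to show that $z$ is constant on the rational points near any real asymmetric $H^*$.

*Step 2: a common basis.* Choose a rational $H^0$ near $H^*$, inside the smallest rational subspace containing $H^*$. Let $H$ be any rational point near $H^*$. There is a $\gamma>0$, depending only on $H^*$, such that no number $\kappa^0\cdot v$ with $v\in\mathbb N^V$ lies in an interval $(\kappa_i^0,\kappa_i^0+\gamma]$.

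Choose lifts $y_i\in F^H_{\kappa_i}$ of the $x_i$. If our neighbourhood is small, there is a rational $b>1$ with $H^0<bH$ and $b\kappa_i\le\kappa_i^0+\gamma$. After transporting $F^{H^0}$ by the isomorphism of Lemma 3.1, we have
$$y_i\in F^{H^0}_{b\kappa_i}=F^{H^0}_{\kappa_i^0}.$$

The monomials $y^v$ with $\operatorname{supp}v\in\Delta$ form a basis of $R$ adapted to $F^H$. Those with $\kappa^0\cdot v\le t$ lie in $F_t^{H^0}$, and span it by a dimension count. So this basis is adapted to both filtrations.

For rational $s\in[0,1]$, put $\kappa^s=(1-s)\kappa^0+s\kappa$, and give $y^v$ the weight $\kappa^s\cdot v$. This defines a multiplicative filtration. For $s>0$ its associated graded ring is $k[\Delta]$, with $y_i\mapsto x_i$. Let $z_s$ be the cycle of the associated graded module of $R/I$. As before, it is supported on the walls.

*Step 3: $z_s$ is constant for $s>0$.* Present $R/I$ as a quotient of the polynomial ring on the $y_i$. By finiteness of the Gröbner fan [St], the initial ideal for $\kappa^s$ changes at only finitely many, rational, values of $s$. On either side of such a value, the initial ideal is a flat limit of the one at that value, under a one-parameter group of diagonal matrices. Such a group fixes each $\mathbb A^\rho$, so the cycle does not change.

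*Step 4: the endpoint.* Let $R^0=\operatorname{gr}_{F^{H^0}}R$, with face primes $P^0_\tau$ given by its chosen identification with $k[\Delta]$. The weights $\kappa$ filter $R^0$, with associated graded ring $k[\Delta]$. For small $s>0$, the cycle $z_s$ is the degeneration of $z(H^0)$ under this filtration. So it remains to prove that $\operatorname{gr}P^0_\tau=P_\tau$.

Both rings are reduced, with equally many components, all of dimension $n$. Additivity of cycles gives a permutation $p$ of the facets with $\operatorname{gr}P^0_\sigma\subset P_{p\sigma}$. Taking $\operatorname{gr}$ preserves $\kappa^0$-Hilbert series. Summing these series over $\sigma$ shows that all the inclusions are equalities.

For each nonempty set $\mathcal S$ of facets we then have
$$\operatorname{gr}\sum_{\sigma\in\mathcal S}P_\sigma^0\ \supset\ \sum_{\sigma\in\mathcal S}P_{p\sigma}.$$
Summing Hilbert series over all $\mathcal S$ again gives equality.

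Every face is an intersection of facets. Thus $\operatorname{gr}$ permutes the face primes, preserving inclusions and Hilbert series. This permutation comes from an automorphism of $\Delta$ fixing $\kappa^0$, which must be the identity. ∎

Call the common cycle $z(M)=\sum m_\rho[\mathbb A^\rho]$. On $|\Sigma(M)|\subset\mathbb R_{\geq0}^V$ define the measure
$$\mu_M=\sum_\rho m_\rho\operatorname{Leb}_\rho,$$
where $\operatorname{Leb}_\rho$ is lattice-normalized Lebesgue measure on the cone of $\rho$.

**Proposition 4.2.** *If $M$ is admissible and $\pi:M'\to M$ is the blowup of an essential stratum, then $\mu_{M'}=\mu_M$ on $|\Sigma(M')|=|\Sigma(M)|$.*

*Proof.* Let $H\in\operatorname{Amp}(M)$ be rational and asymmetric. Approximate $\pi^*H$ by rational asymmetric elements of $\operatorname{Amp}(M')$. All boundary coefficients of $\pi^*H$ are positive, so (5) and (6) give, in the limit,
$$\int e^{-\kappa\cdot v}\,d\mu_{M'}(v)=\int e^{-\kappa\cdot v}\,d\mu_M(v).$$
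This holds for a dense subset of an open set of vectors $\kappa$. By analyticity it holds for all $\kappa\in\mathbb R_{>0}^V$. A measure is determined by its Laplace transform. ∎

## 5. Flipping a wall

**Proposition 5.1.** *Let $M$ be a good model and $\rho$ a wall. There are a sequence of blowups of essential strata $\tilde M\to M$ and an admissible model $M^+$ such that:*

1. *$\tilde M$ is the blowup of an essential stratum of $M^+$;*
2. *some wall of $\Sigma(\tilde M)$ contained in the cone of $\rho$ meets the interior of a maximal cone of $\Sigma(M^+)$.*

*Proof.* Let $C=\bigcap_{i\in\rho}D_i\cong\mathbb P^1$. It meets two further components $D_\pm$, at points $p_\pm$. Put $a_i=-D_i\cdot C$ for $i\in\rho$. After each blowup we keep this notation for the wall being followed.

*Step 1: make the $a_i$ coprime.* Blowing up $D_+\cap D_i$ preserves the wall, raises $a_i$ by one, and leaves the other $a_j$ unchanged. Since $|\rho|\geq2$, we may arrange that two of the $a_i$ differ by one.

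*Step 2: make $C$ contractible.* Fix a rational $H=\sum\kappa_iD_i\in\operatorname{Amp}(M)$. Choose $0<\epsilon<\min\kappa_i$ such that $H-\epsilon E_C$ is nef on the blowup of $M$ along $C$. For large $N$, choose rational numbers
$$\epsilon/2>c_1>\dots>c_N>0,\qquad \sum c_j=H\cdot C.$$

Blow up $p_+$. Then repeatedly blow up the point where the strict transform of $C$ meets the last exceptional divisor, making $N$ blowups in all. This adds $N$ to each $a_i$, so we may assume that all the $a_i$ are positive. They are still coprime, and the new $D_+$ is disjoint from $D_-$.

Let $\pi$ be the composite, and let $E_j$ be the total transforms of the exceptional divisors. Put
$$H_s=\pi^*H-s\sum c_jE_j.$$
For $0\le s\le2$, all boundary coefficients of $H_s$ are positive.

In coordinates $(z_i,x)$ at $p_+$ with $C=\{z_i=0\}$, the map $\pi$ is the blowup of the product of the ideals $(z_i,x^j)$, $1\le j\le N$. The $j$-th ideal defines the divisor $E_1+\dots+E_j$. Hence $-\sum c_jE_j$ is $\pi$-ample, and $H_s$ is ample for small $s>0$.

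The ideal $(z_i,x^N)$ contains the ideal of $C$. So for a nonexceptional irreducible curve $\Gamma\neq C$,
$$\sum c_jE_j\cdot\Gamma\ \le\ c_1\,E_C\cdot\Gamma\ \le\ \frac{c_1}{\epsilon}\,H\cdot\Gamma,$$
where each intersection uses the appropriate strict transform. Thus $H_2$ is nonnegative on every irreducible curve other than $C$.

Now $H_1$ is a convex combination of $H_2$ and an ample $H_s$. So for some rational $A\in\operatorname{Amp}$ we have
$$H_1\cdot C=0,\qquad H_1\cdot\Gamma\geq A\cdot\Gamma\quad(\Gamma\ne C).$$
Since $\Theta\cdot C=0$, the divisor $mH_1-\Theta$ is nef for large $m$. Therefore $mH_1-(K+D-\delta A)$ is ample. For small $\delta>0$ the pair $(M,D-\delta A)$ is klt, so $H_1$ is semiample by the basepoint-free theorem. We have achieved the following.

> $(*)$ There is a projective birational contraction $g:M\to\bar M$ that contracts exactly $C$, and a boundary divisor $H_1$ with positive coefficients that is the pullback of an ample $\mathbb Q$-divisor.

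*Step 3: make every $a_i$ equal to one.* If $a_i>a_j$, let $\pi:M'\to M$ be the blowup of $D_i\cap D_j$. Then $\pi^{-1}(C)$ is the Hirzebruch surface $\mathbb F_{a_i-a_j}$. Its negative section $C'$ is an essential $1$-stratum whose wall lies in the previous wall. For $C'$, the pair $(a_i,a_j)$ is replaced by $(a_i-a_j,a_j)$.

We check that $(*)$ persists. The cone of curves of $M'$ over $\bar M$ is generated by $C'$ and a line $f$ in a fibre of $\pi$. For rational $A'\in\operatorname{Amp}(M')$ and $A\in\operatorname{Amp}(M)$, put
$$Q=A'-\frac{A'\cdot C'}{A\cdot C}\,\pi^*A.$$
Then $Q\cdot C'=0$ and $Q\cdot f>0$, while $K_{M'}+D'\sim\pi^*\Theta$ has degree zero on both curves.

The relative basepoint-free theorem [KM, Theorem 3.24] for $(M',D'-\delta A')$ shows that $Q$ is semiample over $\bar M$. Its contraction, with the divisor $Q+m\pi^*H_1$ for $m\gg0$, satisfies $(*)$ for $C'$.

Euclid's algorithm now reduces us to the case where $(*)$ holds and $N_{C/M}=\mathcal O(-1)^{n-1}$.

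*Step 4: flip.* Let $\tilde M$ be the blowup of $C$. Its exceptional divisor is $E=\mathbb P^1\times\mathbb P^{n-2}$, with normal bundle $\mathcal O(-1,-1)$.

Apply the argument of Step 3 with $C'=\mathbb P^1\times\{\mathrm{pt}\}$. It gives a projective contraction $\tilde M\to M^+$ of $E$ onto $P=\mathbb P^{n-2}$, and an ample boundary divisor on $M^+$ with positive coefficients. By the Fujiki–Nakano criterion [FN], $M^+$ is smooth and $\tilde M$ is its blowup along $P$.

The divisors $\tilde D_\pm$ meet $E$ in disjoint sections of $E\to P$. Their images are therefore smooth, and meet transversally along $P$. The images of the $\tilde D_i$, $i\in\rho$, cut out the coordinate hyperplanes of $P$. Thus $M^+$ is a model and $P$ is an essential stratum.

The complex $\Delta(M^+)$ is obtained by replacing the two facets $\rho\cup\{\pm\}$ with the facets $(\rho\setminus i)\cup\{+,-\}$, $i\in\rho$. It is simplicial because $\{+,-\}$ was not an edge. Its topology is unchanged, and at least three of the four disjoint facets survive. So $M^+$ is admissible.

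The ray of $E$ is generated by $u=\sum_{i\in\rho}e_i$ in $\Sigma(M)$, and by $u=e_++e_-$ in $\Sigma(M^+)$. Hence the wall $(\rho\setminus i)\cup\{u\}$ of $\Sigma(\tilde M)$ lies in the cone of $\rho$. Its relative interior lies in the interior of the maximal cone $(\rho\setminus i)\cup\{+,-\}$ of $\Sigma(M^+)$. ∎

### Proof of Theorem A

Symplectic cohomology commutes with field extension, so we may take $k$ algebraically closed. Suppose first that $n\ge3$, and fix a good model $M$.

Given a wall $\rho$, Propositions 5.1 and 4.2 give
$$\mu_M=\mu_{\tilde M}=\mu_{M^+}.$$
The last measure vanishes on the interiors of the maximal cones of $\Sigma(M^+)$. So $\mu_M$ vanishes on a nonempty open subset of the cone of $\rho$, and $m_\rho=0$. Thus $z(M)=0$ and $I=R$. In other words, $Y$ is regular in codimension one.

The complex $\Delta=\Delta(M)$ is pure, and all its links of positive dimension, including $\Delta$ itself, are connected. By Hochster's formula, $k[\Delta]$ satisfies Serre's condition $S_2$ over every field.

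Let $\mathcal R$ be the Rees algebra for an integral polarization, so that $\mathcal R/(t)=k[\Delta]$ and $\mathcal R[t^{-1}]=R[t^{\pm1}]$. By [EGA, 5.12.2], $\mathcal R$ is $S_2$ at its irrelevant ideal. By the grading it is $S_2$ everywhere. Hence $R$ is $S_2$, and is normal by Serre's criterion.

Since $\operatorname{gr}R$ is reduced, every idempotent of $R$ lies in $F_0R=k$. So $R$ is a domain.

In characteristic zero we argue as in [P, §5.3 and Appendix B]. The ring $k[\Delta]$ is Gorenstein and Du Bois. Both properties pass to $\mathcal R$, the second by [KS], and then to $R$. The canonical module of the positively graded Gorenstein ring $\mathcal R$ is free, hence so is that of $R$. Finally, a normal Gorenstein Du Bois variety is log canonical [Kov].

If $n\le2$, apply the above to $X\times(\mathbb C^*)^2$. We use the Künneth isomorphism [Oa]; its multiplicative form also follows from the Künneth theorem of [GPS] and the isomorphism $SH^*\cong HH^*$ of [Ga]. There is no symplectic cohomology in negative degrees [GP], so
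$$SH^0\big(X\times(\mathbb C^*)^2\big)\cong R[s_1^{\pm1},s_2^{\pm1}].$$
All the asserted properties descend to $R$. ∎

## 6. Mirror symmetry over the smooth locus

Now let $(M,D)$ and $k$ be as in Theorem B, with $n$ arbitrary. After blowing up strata, we may assume that $\Delta=\Delta(M)$ is simplicial.

The tori $T_\sigma$ around the $0$-strata are homologous up to sign. Indeed, the normal torus bundle over the interior $\mathbb C^*$ of a $1$-stratum is homotopy equivalent to each of its two end tori, and the facets are connected through walls.

We need two further results from [P].

**(P2)** ([P, Theorem 1.1, §§5.1, 5.4], using [Ga, GPS, CDGG].) *The category $\mathcal C=\operatorname{Perf}\mathcal W(X)$ has an $R$-linear model whose total morphism cohomologies are finite over $R$. It is smooth over $k$ and weakly $n$-Calabi–Yau. Its Hochschild cohomology is $SH^*(X)$, which vanishes in negative degrees.*

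**(P3)** ([P, §4.4, proof of Theorem 1.1(c)].) *After Hamiltonian isotopies of two branes $L_0,L_1$, there is a spectral sequence of finite graded $k[\Delta]$-modules converging to the filtered $R$-module $WF^*(L_0,L_1)$. Its first page has a basis of chords. These form finitely many families $\{x_v\}_{v\in\mathbb N^\tau}$, $\tau\in\Delta$, with weights $\kappa\cdot v+\mathrm{const}$.*

*For a facet $\sigma$, the families are indexed by pairs $(\alpha_0,\alpha_1)\in(L_0\cap T_\sigma)\times(L_1\cap T_\sigma)$. In action-angle coordinates $(p,\varphi)$ near $T_\sigma$, the brane $L_j$ consists of the sheets $\{\varphi=\alpha_j\}$. The Hamiltonian there is a convex function $G(p)$ with nondegenerate chords.*

As $R$ is a domain, we may define
$$\chi(L_0,L_1)=\sum_i(-1)^i\operatorname{rank}_RWF^i(L_0,L_1).$$

**Lemma 6.1.** $\chi(L_0,L_1)=\pm(L_0\cdot T)(L_1\cdot T)$.

*Proof.* For a finite graded $k[\Delta]$-module $N$ with a parity, put
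$$\varepsilon(N)=\sum_{\sigma\text{ facet}}\frac{\operatorname{rank}_\sigma N^{\rm even}-\operatorname{rank}_\sigma N^{\rm odd}}{\kappa_\sigma}.$$
This is the coefficient of $t^n/n!$ in the signed dimension of the part of weight at most $t$. It is unchanged on taking cohomology with respect to an odd $k[\Delta]$-linear differential.

The boundaries in (P3) form an ascending chain of submodules of $E_1$, so the spectral sequence stabilizes. By additivity of cycles,
$$\varepsilon(E_1)=\varepsilon(E_\infty)=\chi(L_0,L_1)\sum_\sigma\kappa_\sigma^{-1}.$$

Only the families attached to facets contribute to $\varepsilon(E_1)$. Up to a universal convention, the parity of such a chord is the sign of an intersection of $\{\varphi=\alpha_0+\nabla G(p)\}$ with $\{\varphi=\alpha_1\}$. The Hessian of $G$ is positive definite at that point. So this sign is a universal sign times the product of the signs of $\alpha_j\in L_j\cap T_\sigma$. Summing gives
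$$\varepsilon(E_1)=\pm\sum_\sigma\frac{(L_0\cdot T_\sigma)(L_1\cdot T_\sigma)}{\kappa_\sigma}.$$
Since $[T_\sigma]=\pm[T]$, the lemma follows. ∎

The cocores of a Weinstein structure generate $H^n(X;\mathbb Z)$. Their intersection numbers with $T$ therefore have greatest common divisor $d$. In particular, some brane $L$ has $L\cdot T\neq0$.

**Proposition 6.2.** *Suppose that $L\cdot T\neq0$. Then, over $U$, the object $L$ generates $\mathcal C$ and its endomorphism algebra is a derived Azumaya algebra.*

*Proof.* The assertion is local. Let $B=R[1/f]$ be smooth, with étale coordinates $x_1,\dots,x_n$. Replace $\mathcal C$ by its localization at $f$. It is still smooth and $n$-Calabi–Yau, and now $HH^0(\mathcal C)=B$. All its morphism complexes are perfect over $B$.

Put $\mathcal A=\operatorname{End}(L)$. Tensor products are derived, and Hochschild groups are taken over $k$.

*Step 1: the Calabi–Yau class comes from $B$.* Consider the $B$-linear functors
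$$i=L\otimes_B-:\operatorname{Perf}B\to\mathcal C,\qquad j=\operatorname{Hom}(L,-):\mathcal C\to\operatorname{Perf}B.$$
The composite $ji$ is tensor product with $\mathcal A$. It acts on $HH_*(B)=\Omega_B^*$ as multiplication by $\chi(L,L)$, which is nonzero by Lemma 6.1.

Hence $i_*:\Omega_B^n\to HH_n(\mathcal C)$ is a split injection between free $B$-modules of rank one, and so is an isomorphism. The class
$$c=i_*(dx_1\wedge\dots\wedge dx_n)$$
is therefore a unit multiple of the Calabi–Yau class.

*Step 2: generation.* This is the algebraic form of Abouzaid's generation argument [Ab]. Let $\mathcal N=\mathcal C(L,-)\otimes_B\mathcal C(-,L)$, with its composition map to the diagonal bimodule $\mathcal C$. The class $c$ lifts to
$$HH_n(B,\mathcal A)=HH_n(\mathcal C,\mathcal N)=\operatorname{Hom}(\mathcal C^![n],\mathcal N).$$
Since $c:\mathcal C^![n]\to\mathcal C$ is an isomorphism, the map $\mathcal N\to\mathcal C$ has a section. Thus each object $F$ is a summand of $L\otimes_B\operatorname{Hom}(L,F)$, and $L$ generates.

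Put $\mathcal E=\mathcal A\otimes_k\mathcal A^{op}$ and $\mathcal E_B=\mathcal A\otimes_B\mathcal A^{op}$. We have also shown that $\mathcal A$ is a summand of $\mathcal E_B$ as an $\mathcal E$-module. The next two steps give an $\mathcal E_B$-linear splitting.

*Step 3: a top polyvector.* Iterated brackets are used in a similar way in [Bu].

Cap product with $c$ identifies $HH^*(\mathcal A)$ with $HH_{n-*}(\mathcal A)$. Write $i_*(1)=\zeta\cap c$ with $\zeta\in HH^n(\mathcal A)$.

For $x\in B$, let $\mathcal L_x$ be the commutator of Connes' operator with multiplication by $x$. It commutes with $i_*$ and equals $dx\wedge-$ on $\Omega^*_B$. Also $\mathcal L_xc=0$, because $HH_{n+1}\cong HH^{-1}=0$. The Cartan identities for Hochschild invariants [TT] therefore give
$$\mathcal L_x(\xi\cap c)=\pm[x,\xi]\cap c.$$
Apply this to $c=\mathcal L_{x_1}\cdots\mathcal L_{x_n}(\zeta\cap c)$. We find $[x_1,[\dots[x_n,\zeta]\dots]]=\pm1$. Its component of length zero says that
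$$\sum_{w\in S_n}\operatorname{sgn}(w)\,\zeta(x_{w(1)},\dots,x_{w(n)})=\pm1\quad\text{in }H^0(\mathcal A).\tag{7}$$

*Step 4: separability over $B$.* Let $\mathcal A'=\mathcal E_B\otimes_{\mathcal E}\mathcal A$. The Postnikov filtration of $B\otimes_{B\otimes_kB}B$ gives $\mathcal A'$ a finite filtration by $\mathcal E_B$-modules, with quotients
$$\mathcal A\otimes_B\Omega_B^p[p],\qquad 0\le p\le n.\tag{8}$$
Its bottom term is a map $\mathcal A[n]\to\mathcal A'$ that sends $1$ to the image of $dx_1\wedge\dots\wedge dx_n$.

By adjunction, $\zeta$ gives an $\mathcal E_B$-linear map $\mathcal A'\to\mathcal A[n]$. The composite $\mathcal A[n]\to\mathcal A[n]$ sends $1$ to the left side of (7), up to a nonzero scalar. It is therefore an isomorphism, and $\mathcal A[n]$ is a summand of $\mathcal A'$ over $\mathcal E_B$.

By Step 2, $\mathcal A'$ is a summand of $\mathcal E_B\otimes_{\mathcal E}\mathcal E_B$. As a left $\mathcal E_B$-module, this is a finite sum of shifts of $\mathcal E_B$. Consequently, maps out of $\mathcal A$ lift along every $\mathcal E_B$-linear map that is surjective on cohomology. In particular, the multiplication map $\mathcal E_B\to\mathcal A$ has an $\mathcal E_B$-linear section.

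*Step 5: the fibres.* Let $y$ be a geometric point of $\operatorname{Spec}B$. By Step 4 and the Künneth formula, the finite-dimensional graded algebra $H^*(\mathcal A_y)$ is separable. It is thus a product of graded matrix algebras, and its centre lies in degree zero.

The complex $\mathcal Z=\operatorname{RHom}_{\mathcal E_B}(\mathcal A,\mathcal A)$ is a summand of $\mathcal A$, and its fibre at $y$ is this centre. So $\mathcal Z$ is a projective $B$-module in degree zero. Applying $\operatorname{RHom}_{\mathcal E_B}(-,\mathcal A)$ to (8) gives
$$HH^p(\mathcal A)\cong\mathcal Z\otimes_B\textstyle\bigwedge^pT_B.\tag{9}$$
For $p=0$ this says that $\mathcal Z=B$.

Each $H^*(\mathcal A_y)$ is therefore a single graded matrix algebra. Hence $\mathcal A$ has full support, and $\mathcal E_B\to\operatorname{REnd}_B(\mathcal A)$ is an isomorphism on every fibre. Thus $\mathcal A$ is a derived Azumaya algebra. ∎

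### Proof of Theorem B

By Toën [To], a derived Azumaya algebra on $U$ is étale-locally Morita trivial, and its module category is classified by an element of
$$H^1_{\text{ét}}(U,\mathbb Z)\times H^2_{\text{ét}}(U,\mathbb G_m).$$
The first group vanishes because $U$ is normal. Proposition 6.2 therefore gives the equivalence with $\operatorname{Perf}(U,\alpha)$.

Suppose that a brane $L$ corresponds to a twisted complex of rank $r$. Then $r^2=\chi(L,L)$, so $r=\pm L\cdot T$ by Lemma 6.1. The determinant of this complex is an $r\alpha$-twisted line bundle, so $r\alpha=0$. Applying this to the cocores gives $d\alpha=0$.

Finally, the isomorphisms (9) do not depend on the coordinates. They glue to give $SH^p(X)|_U\cong\bigwedge^pT_U$. ∎
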